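\documentclass{amsart}
\usepackage{amssymb}

\def\P{{\mathbb P}}
\def\A{{\mathbb A}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\O{{\mathcal O}}
\def\M{{\mathcal M}}
\def\K{{\mathcal K}}
\def\cS{{\mathcal S}}
\def\cC{{\mathcal C}}
\def\fX{{\mathfrak X}}
\def\fC{{\mathfrak C}}
\def\m{{\mathfrak m}}
\def\Spec{\operatorname{Spec}}
\def\Spf{\operatorname{Spf}}
\def\Ext{\operatorname{Ext}}
\def\cExt{\mathcal{E}xt}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Rational curves, nodality, and K3 surfaces in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that every rational curve in the primitive class of a general K3
surface of genus at least $3$ is nodal, in any characteristic. Over the
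complex numbers this is a theorem of Chen. We deduce that the Yau--Zaslow
formula gives the actual number of such curves, with no multiplicities, in
every characteristic. The proof specializes to a non-normal elliptic surface,
near whose fibers the self-intersections of a rational curve are governed by
an explicit equation in one variable.
\end{abstract}
\maketitle

\section{Introduction}

Given a K3 surface $S$ with a primitive polarization $L$ of degree $2g-2$,
one may ask how many rational curves lie in $|L|$, and what singularities they
have. Over $\C$ both questions are settled for general $(S,L)$. Yau and Zaslow
\cite{yz} predicted that the number of curves is the coefficient $N_g$ in
$$\sum_{g\geq 0}N_gq^g=\prod_{n\geq 1}(1-q^n)^{-24}.$$
Beauville \cite{be} and Bryan--Leung \cite{bl} proved this for suitably
weighted counts. Chen \cite{ch2} then proved that all the curves are nodal, so
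that all the weights are $1$.

In characteristic $p$, much is known about the existence of rational curves
(see \cite{bht}, \cite{cgl}), but Chen's theorem does not pass to the special
fiber. Under reduction, nodes can degenerate and distinct curves can collide,
and nothing formal prevents this from happening over the entire moduli space
modulo $p$. Spreading out gives the theorem for fixed $g$ and all $p$ outside
an unspecified finite set, and to our knowledge nothing more was known for
arbitrary $g$. In this paper we show that there are no exceptional primes.

Fix an algebraically closed field $k$ of characteristic $p\geq 0$, and
$g\geq 3$. Let $\M$ be the Deligne--Mumford stack of primitively polarized K3
surfaces of degree $2g-2$ over $k$ \cite{ri}. Let $\K_g$ be the irreducible
component containing the general elliptic K3 surface with section $\sigma$ and
fiber $F$, polarized by $\sigma+gF$. We have $\K_g=\M$ if $p=0$, and also, by
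Madapusi Pera \cite{mp}, if $p$ is odd and $p^2\nmid g-1$. A rational curve
will always mean an integral curve of geometric genus $0$. Our main result is
the following.

\begin{thm}\label{nodal}
For all $(S,L)$ in a dense open subset of $\K_g$, every curve in $|L|$ is
integral, and every rational curve in $|L|$ is nodal.
\end{thm}

The proof does not use Chen's theorem, and so gives another proof of it when
$p=0$. Next, because a nodal rational curve deforms uniquely along with its
polarized surface, we can compare with characteristic $0$ and conclude that
the Yau--Zaslow formula is enumerative.

\begin{thm}\label{count}
For all $(S,L)$ in a dense open subset of $\K_g$, the linear system $|L|$
contains exactly $N_g$ rational curves.
\end{thm}

Specializing to an elliptic surface polarized by $\sigma+gF$, and unrolling a
nodal fiber into an infinite chain of lines, are ideas of \cite{bl}; the same
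specialization is the starting point of \cite{ch2}. Our first observation is
that after deforming the surface, the unrolled neighborhood of the fiber is
still fibered over a disc, and a rational curve lifts to a section of this
fibration. Its singularities are therefore the intersections of a section with
its translates. To see that these are transverse without restricting $p$, we
specialize further, to a surface all of whose fibers are nodal. This only
controls some of the singular fibers of the elliptic surface, but they are all
conjugate, and that suffices. Degenerations with an elliptic double curve, on
which two degree $2$ pencils differ by a translation, were used earlier in
\cite{clm} and \cite{ch1}.

We make no claim about components of $\M$ other than $\K_g$, should any exist
when $p=2$ or $p^2\mid g-1$, nor about multiples of $L$. We omit $g=2$ because
$\sigma+2F$ is not ample.

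\section{Deformation Theory}

Let $\A$ be the affine space of tuples $a=(a_1,a_2,a_3,a_4,a_6)$ with
$a_i\in H^0(\P^1,\O(2i))$. Each $a$ determines a Weierstrass surface
$\rho:S_a\to\P^1$,
$$y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6,$$
with section $\sigma$ at infinity. It is an integral local complete
intersection with trivial dualizing sheaf. We write $\O(F)=\rho^*\O(1)$ and
$L=\O(\sigma+gF)$, which is ample because $g\geq 3$. Since
$\rho_*\O(\sigma)=\O$,
\begin{equation}\label{members}
\text{every member of $|L|$ on $S_a$ is the sum of $\sigma$ and $g$ fibers.}
\end{equation}
In particular, $\rho$ is determined by $(S_a,L)$.

In every characteristic, the singular Weierstrass cubics form an irreducible
hypersurface in the space of all Weierstrass cubics, and the cuspidal ones
have codimension $2$. Also, being singular at a given point off $\sigma$
imposes four independent linear conditions on $S_a$. Hence for general $a$ the
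surface $S_a$ is a K3 surface whose singular fibers are nodal. Moreover, the
variety of pairs $(a,z)$ with $\rho^{-1}(z)$ singular is irreducible, so the
singular fibers of the generic Weierstrass surface lie over a single closed
point of $\P^1_{k(\A)}$. Let $\nu$ be the point of $\M$ defined by the generic
Weierstrass surface.

We use the following facts from \cite{de}. The deformations of a K3 surface
are unobstructed and have $20$ parameters, also over the Witt vectors. A line
bundle extends precisely over a closed subscheme defined by one equation, and
this subscheme is a smooth hypersurface if the class of the line bundle in
$H^1(\Omega^1)$ is non-zero.

\begin{lem}\label{divisor}
The stack $\M$ is smooth at $\nu$, and $\nu$ has codimension at most $1$.
\end{lem}

\begin{proof}
Take $a$ general. Since $L\cdot F=1$, the class of $L$ in $H^1(\Omega^1)$ is
non-zero, so $\M$ is smooth at $(S_a,L)$. Within the deformation space of
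$(S_a,L)$, the bundle $\O(F)$ extends over a locus of codimension at most $1$.
There $\O(\sigma)$ extends as well. Both bundles have vanishing $H^1$, so the
fibration and its section extend, and the surfaces over this locus are again
Weierstrass surfaces.
\end{proof}

We now introduce the degenerate surface. Choose $a\in\A(k)$ as follows. The
curve $E$ given by $\zeta^2+a_1\zeta=a_2$ should be smooth, hence of genus
$1$, and ordinary if $p>0$. Writing $\delta:E\to\P^1$ for the double cover,
$a_6$ should have a simple zero $z_0$ over which $\delta$ is \'etale. Put
$S_0=S_{(a_1,a_2,0,0,0)}$. This surface is singular along the curve
$D\cong\P^1$ given by $x=y=0$. Setting $\zeta=y/x$, so that
$x=\zeta^2+a_1\zeta-a_2$, we see that its normalization is the ruled surface
$Y=\P(\delta_*\O_E)$, and that $S_0$ is obtained by pinching $E\subset Y$ to
$D$ via $\delta$. That is, omitting pushforwards, we have an exact sequence
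\begin{equation}\label{pinch}
0\to\O_{S_0}\to\O_Y\oplus\O_D\to\O_E\to 0.
\end{equation}
Thus $H^1(S_0,\O)=0$ and $H^2(S_0,\O)\cong H^1(E,\O)$. If $p>0$, Frobenius is
non-zero on the latter group.

Let $H=\delta^*\O(1)$. Then $Y=\P(\delta_*H^g)$, and $L$ pulls back to the
tautological bundle. This description can be deformed. Over an Artin local
$k$-algebra, suppose we are given deformations of $a_1,a_2$, and hence of
$\delta$ and $H$, together with two further line bundles $H'$ and $H''$ on $E$
deforming $H$ and $H^g$ respectively. The pencil $|H'|$ gives a deformation
$\delta'$ of $\delta$, and $E$ embeds in $Y'=\P(\delta'_*H'')$. Pinching $Y'$
along the \emph{original} map $\delta$, as in \eqref{pinch}, gives a flat
deformation $S(H',H'')$ of $S_0$. Line bundles on $Y$ extend uniquely to $Y'$,
and a line bundle on $S(H',H'')$ pulls back on $E$ to a power of $H$.
Therefore:
\begin{equation}\label{extend}
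\text{$\O(F)$ extends only if $H'\cong H$, and $L$ extends if and only if
$H''\cong H^g$.}
\end{equation}

The next argument is modelled on Friedman's \cite{fr} for surfaces with normal
crossings.

\begin{lem}\label{unobstructed}
Deformations of the pair $(S_0,L)$ are unobstructed.
\end{lem}

\begin{proof}
Let $\Omega$ be the sheaf of K\"ahler differentials of $S_0$. Obstructions to
deforming $S_0$ lie in $\Ext^2(\Omega,\O)$, which is dual to $H^0(\Omega)$. A
global section of $\Omega$ vanishes on the rational surface $Y$, and so is a
torsion section. Put $T^1=\cExt^1(\Omega,\O)$. The conormal sequence of $S_0$
in its ambient $\P^2$-bundle is a locally free resolution of $\Omega$.
Dualizing it twice identifies the torsion subsheaf of $\Omega$ with
$\cExt^1(T^1,\O)$. Hence
$$H^0(\Omega)=\Ext^1(T^1,\O)=H^1(T^1)^*.$$
Now $T^1$ is the restriction of the normal bundle to the singular subscheme,
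which agrees with $D$ away from finitely many points. The normal bundle has
degree $12$ on $D$, so $H^1(T^1)=0$.

The obstruction to extending $L$ lies in the one-dimensional space $H^2(\O)$.
By \eqref{extend}, there is a first-order deformation $S(H,H'')$ to which $L$
does not extend. So the map $\Ext^1(\Omega,\O)\to H^2(\O)$ defined by $L$ is
surjective, and any obstruction to extending $L$ can be removed by changing
the chosen lift of the surface.
\end{proof}

Let $\Lambda$ be the completed local ring of $\A$ at $a$, and continue to
write $a_i$ for the universal coefficients. We have two deformations of
$(S_0,L)$. Over $\Lambda[[s]]$ there is the Weierstrass family with
coefficients
$$(a_1,\,a_2,\,sa_3,\,sa_4,\,sa_6).$$
For the second, identify the formal completion of the Picard scheme of
$E/\Lambda$ along the identity with $\Spf\Lambda[[t]]$, and let $\tau$ be the
universal line bundle. This gives the formal family $S(H\otimes\tau,H^g)$ over
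$\Lambda[[t]]$, to which $L$ extends.

The two families agree over $\Lambda$. They therefore glue to a formal
deformation of $(S_0,L)$ over $R/(st)$, where
$$R=\Lambda[[s,t]].$$
By Lemma \ref{unobstructed} this extends over $R$, and since $L$ is ample it is
algebraizable. We obtain a flat projective family $\cS\to\Spec R$, with a line
bundle still denoted $L$, which restricts to the first family on $t=0$ and to
the second on $s=0$. The fiber over the prime $(t)$ is a base change of the
generic Weierstrass surface. In particular $\cS$ is a family of K3 surfaces
over $R_{(t)}$. Let $K$ be the fraction field of $R$.

\begin{lem}\label{integral}
Every member of $|L|$ on $\cS_{\bar K}$ is integral.
\end{lem}

\begin{proof}
Suppose a member is the sum of two non-zero effective divisors. Specialize
along a discrete valuation ring $V$ dominating $R_{(t)}$ over whose fraction
field both are defined. By \eqref{members}, one of them specializes to a sum
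of $m\geq 1$ fibers. So $\O(mF)$ extends over $V$. We show that this is
impossible, by an argument going back to Artin \cite{ar}.

The obstruction to extending $\O(F)$ from $R/(t)$ to $R/(t^2)$ is an element
$o$ of $H^2(\cS_{t=0},\O)$, which is free of rank $1$ over $R/(t)$. By
\eqref{extend}, $o$ is non-zero at the closed point, so it is a generator.
Lift transition functions for $\O(F)$ over $R_{(t)}$. Their coboundary has the
form $1+to_{ijl}$, where $o_{ijl}$ represents $o$ modulo $t$. Write $m=m'q$,
with $q$ a power of $p$ and $m'$ invertible in $k$ (take $q=1$ if $p=0$). The
$m$th powers of the transition functions have coboundary
$1+m't^qo_{ijl}^q$ modulo $t^{q+1}$. The class of $o_{ijl}^q$ is again a
generator, since Frobenius is non-zero on $H^2(S_0,\O)$. Thus $\O(mF)$ extends
over $V/t^qV$, uniquely because $H^1(\O)=0$, and this extension is obstructed
at the next order.
\end{proof}

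\section{Curves Near a Nodal Fiber}

Fix $z\in\P^1(k)$ over which $\delta$ is \'etale. The fiber $F$ of $S_0$ over
$z$ is a nodal cubic. It has an \'etale cover $\tilde F$ with group $\Z$, which
is an infinite chain of lines $F_j$; we call $F_{j-1}\cap F_j$ the $j$th node.
Let $\fX$ be the formal completion of $\cS$ along $F$. The cover extends
uniquely to an \'etale cover $\tilde\fX\to\fX$. Although $\rho$ does not extend
to $\cS$, it does extend to $\tilde\fX$, in the following sense.

\begin{lem}\label{chain}
We have $H^0(\tilde\fX,\O)=R[[w]]$, where $w$ lifts a local parameter of
$\P^1$ at $z$. There are elements $Q_j$ of the maximal ideal of $R[[w]]$ such
that $\tilde\fX$ is the union of the formal affine charts
$$U_j:\qquad u_{j-1}\cdot u_j^{-1}=Q_j\qquad(j\in\Z)$$
over $R[[w]]$. Here $u_{j-1}$ and $u_j^{-1}$ are the coordinates on $U_j$, and
$U_j$ is glued to $U_{j+1}$ along the locus where $u_j$ is invertible.
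\end{lem}

\begin{proof}
We have $H^0(\tilde F,\O)=k$ and $H^1(\tilde F,\O)=0$. Filter the structure
sheaf of $\tilde\fX$ first by powers of $\m_R$, and then by powers of the local
parameter. The graded pieces are sums of copies of $\O_{\tilde F}$, so the
local parameter lifts to a function $w$. The map $\tilde\fX\to\Spf R[[w]]$ is
flat by the fiberwise criterion, and has closed fiber $\tilde F$. The same
vanishing now gives the ring of functions.

The tangent sheaf of $\tilde F$ is the pushforward of the structure sheaf of
its normalization, so it has no higher cohomology. Hence at each order the
lifts of a deformation of $\tilde F$ are classified by their effect on the
nodes. Varying the $Q_j$ realizes all such effects, so induction on the order
gives the stated form.
\end{proof}

The generator of the covering group acts on $R[[w]]$ by an $R$-automorphism
$\varphi$. The non-smooth locus of $\tilde\fX$ over $R[[w]]$ at the $j$th node
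maps isomorphically to the locus $Q_j=0$. So $\varphi$ shifts the sequence of
ideals $(Q_j)$ by one step.

\begin{lem}\label{nodes}
If $a_6(z)\neq 0$, each $Q_j$ is $s$ times a unit. If $z=z_0$, each $Q_j$ is
$s(w-c_j)$ times a unit, where the $c_j\in\m_R$ have pairwise distinct images
in $R/(s,\m_\Lambda)=k[[t]]$.
\end{lem}

\begin{proof}
The pinched family is singular along $D$, so $s$ divides $Q_j$. Modulo $t$, we
may compute $Q_j$ up to a unit as the critical value of the Weierstrass
equation, which is $\pm sa_6$ modulo $s^2$. So $Q_j/s$ is congruent to a unit
times $a_6$ modulo $\m_R$, and the stated forms follow by Weierstrass
preparation.

It remains to compute $\varphi$ over $k[[t]]$. There $\tilde\fX$ is a chain of
copies of the completion of $Y'$ along a ruling. Each copy contains two formal
branches $E_+$ and $E_-$ of $E$. Let $\iota$ and $\iota'$ be the involutions of
$E$ defined by $|H|$ and $|H\otimes\tau|$. The branch $E_+$ of one copy is
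glued to the branch $E_-$ of the next by $\iota$. On the other hand, a global
function is constant along the rulings of each copy, so its restrictions to
the two branches of that copy correspond under $\iota'$. Thus if we identify
$\Spf k[[t,w]]$ with the branch $E_+$ of one copy, $\varphi^{\pm 1}$ becomes
$\iota\iota'$, which is translation by $\pm\tau$. The points $c_j$ are the
successive translates of $c_0$. Since $\tau$ is a non-constant point of an
elliptic curve over $k$, it has infinite order, and they are distinct.
\end{proof}

We can now describe the singularities which specialize to $F$. When $z=z_0$
and $v$ is a valuation on $R$, we put
$$\beta(v)=\sum_{i\neq j,\ |i|,|j|\leq 4g}v(c_i-c_j).$$

\begin{prop}\label{local}
Let $R\to V$ be an injective local homomorphism to a complete discrete
valuation ring with algebraically closed residue field and valuation $v$. Let
$\Gamma\in|L|$ be a rational curve on the geometric generic fiber of $\cS_V$,
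and let $P$ be a singular point of $\Gamma$ which specializes to a point of
$F$. Then $a_6(z)=0$. If $z=z_0$ and $v(s)>9g\beta(v)$, then $P$ is a node.
\end{prop}

\begin{proof}
We may assume that $a_6(z)\neq 0$ or $z=z_0$. We base change $\fX$ and
$\tilde\fX$ to $V$, and pass freely to finite extensions of $V$. Let $\varpi$
be a uniformizer.

We first show that $\Gamma$ lifts to a section. Its normalization extends to a
stable map $f:\cC\to\cS_V$ of genus $0$. By \eqref{members}, one component
$C_0$ of the closed fiber maps isomorphically to $\sigma$, and the others map
into fibers, with total degree $g$. Contracting all components but $C_0$ gives
a birational morphism $\cC\to\P^1_V$. The set $Z=f^{-1}(F)$ is the fiber of
this morphism over the point of $C_0$ above $z$, so it is a point or a tree of
lines. Let $\fC$ be the completion of $\cC$ along $Z$. By the theorem on formal
functions, $H^0(\fC,\O)$ is the completed local ring of $\P^1_V$ at that point,
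and the generic fiber of $\fC$ is the corresponding open disc in the
normalization of $\Gamma$.

Since $Z$ is simply connected, $f$ lifts to maps $f_n:\fC\to\tilde\fX$ for
$n\in\Z$, indexed so that $f_n(C_0\cap Z)$ is a smooth point of $\tilde F$
lying on $F_n$. The function $f_n^*w$ restricts to a local parameter on $C_0$.
Hence $f_n^*:V[[w]]\to H^0(\fC,\O)$ is an isomorphism. On generic fibers,
$f_n$ is therefore a section $\sigma_n$ of $\tilde\fX$ over the open $w$-disc.
Choose a lift $\tilde P$ of $P$. As the cover is \'etale, the branches of
$\Gamma$ at $P$ are identified with those sections $\sigma_n$ which pass
through $\tilde P$. In particular, the branches are smooth, so there are at
least two. We choose $\tilde P$ so that the least index which occurs is $0$.
The connected set $f_n(Z)$ contains at most $g$ components of $\tilde F$. So it
lies in the charts $U_j$ with $n-g\leq j\leq n+g+1$, and all indices which
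occur at $\tilde P$ lie between $0$ and $2g$.

Next we compare two sections. The $u_i$ are meromorphic functions on
$\tilde\fX$ satisfying $u_{j-1}=Q_ju_j$. Each becomes regular on any given
finite set of charts after multiplication by a product of the $Q_j$. So
$u_i(\sigma_n)$ lies in the fraction field of $V[[w]]$, and the ratio
$$\Phi_n=u_i(\sigma_n)/u_i(\sigma_0)$$
is independent of $i$. We compute its divisor. The function $u_n$ is a unit at
$f_n(C_0\cap Z)$, so $u_n(\sigma_n)$ has order $0$ along $\varpi=0$. By Lemma
\ref{nodes}, $\Phi_n$ has the same order as $s^n$ along $\varpi=0$.

Now let $b$ be a point of the disc, and suppose $\sigma_n(b)$ lies in the chart
$U_j$. Then $u_{j-1}(\sigma_n)$ and $u_j^{-1}(\sigma_n)$ are regular at $b$,
and their product $Q_j$ has at most a simple zero there. So some $u_i$, with
$|i-n|\leq g+1$, is finite and non-zero at $\sigma_n(b)$, and then $(w,u_i)$ are
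local coordinates at that point. If $b$ is not one of the $c_j$, it follows
that every $u_l(\sigma_n)$ has order $0$ at $b$. If $b=c_j$, then $Q_j$ is the
only one of the $Q_l$ vanishing at $b$. Hence $u_j(\sigma_n)$ has order $0$ at
$b$ if $i\geq j$, and order $-1$ if $i<j$. Since $V[[w]]$ is factorial, we
conclude that for $0<n\leq 2g$,
\begin{equation}\label{ratio}
\Phi_n=s^n\,\epsilon\,G_0/G_\infty,
\end{equation}
where $\epsilon\in V[[w]]^\times$, and $G_0,G_\infty$ are coprime products of
distinct factors $w-c_j$ with $|j|\leq 4g$. If $a_6(z)\neq0$, both products are
empty.

Let $b=w(\tilde P)$, and suppose $\sigma_n$ passes through $\tilde P$, with
$n>0$. Then $\Phi_n(b)=1$, and the intersection multiplicity of $\sigma_0$ and
$\sigma_n$ at $\tilde P$ is the order of vanishing of $\Phi_n-1$ at $b$. If
$a_6(z)\neq 0$, then \eqref{ratio} gives $v(\Phi_n(b))=nv(s)>0$, a
contradiction. This proves the first assertion.

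Finally, suppose $z=z_0$ and $v(s)>9g\beta$, where $\beta=\beta(v)$. We have
$$G_\infty(b)=s^n\epsilon(b)G_0(b),$$
and $\deg G_\infty\leq 9g$. So some root $c_j$ of $G_\infty$ satisfies
$v(b-c_j)>\beta$. For all other $i$ with $|i|\leq 4g$ we then have
$v(b-c_i)=v(c_j-c_i)\leq\beta$; in particular, $j$ depends only on $b$, and not
on $n$. Write $G_\infty=(w-c_j)G_1$. Both $G_0(b)$ and $G_1(b)$ have valuation
between $0$ and $\beta$, so
\begin{equation}\label{distance}
|v(b-c_j)-nv(s)|\leq\beta.
\end{equation}
As $v(s)>2\beta$, at most one $n$ satisfies \eqref{distance}. Thus $\Gamma$ has
exactly two branches at $P$. The derivative of $G_\infty-s^n\epsilon G_0$ at
$b$ is
$$G_1(b)+(b-c_j)G_1'(b)-s^n(\epsilon G_0)'(b).$$
The first term has valuation at most $\beta$, and the other two have valuation
greater than $\beta$. So the derivative is non-zero, and the branches are
transverse.
\end{proof}

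\section{The General K3 Surface}

To apply Proposition \ref{local}, we need to know where a singular point
specializes under a valuation of our choosing. The first assertion of the
proposition is what makes this possible.

\begin{lem}\label{connected}
Let $P$ be a singular point of a rational curve in $|L|$ on $\cS_{\bar K}$, and
let $\Xi\subset\cS$ be the closure of its image. If $\Xi$ meets the fiber of
$S_0$ over $z_0$, then $P$ is a node.
\end{lem}

\begin{proof}
The scheme $\Xi$ is integral, and proper over the complete local ring $R$, so
its closed fiber $\Xi_0$ is connected. Every closed point of $\Xi_0$ is the
specialization of $P$ along some $R\to V$ as in Proposition \ref{local}. Hence
$\rho(\Xi_0)$ lies in the finite set made up of the zeros of $a_6$ and the
branch points of $\delta$. It follows that $\rho(\Xi_0)=\{z_0\}$.

Let $v$ be the weighted order of vanishing on the power series ring $R$, where
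$s$ has weight $N$, and $t$ and the parameters of $\Lambda$ have weight $1$. By
Lemma \ref{nodes}, $\beta(v)$ is bounded independently of $N$. So for $N$ large
we have $v(s)>9g\beta(v)$. Extend $v$ to a finite extension of $K$ over which
$P$ and the curve are defined, and then to a ring $V$ as in Proposition
\ref{local}. The point $P$ specializes into $\Xi_0$, hence into the fiber over
$z_0$, and the proposition shows that it is a node.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nodal}]
Let $\xi$ be the generic point of $\K_g$. The family $\cS$ defines a morphism
$\Spec R_{(t)}\to\M$ taking the closed point to $\nu$. By Lemma \ref{integral}
and \eqref{members}, it does not take the generic point to $\nu$. By Lemma
\ref{divisor}, it follows that $\nu$ has codimension exactly $1$, and that the
generic point maps to $\xi$. On an \'etale chart, and after strict
henselization, the morphism is thus an extension of discrete valuation rings,
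so it is flat.

The two conditions in the theorem are constructible, so it is enough to verify
them on the geometric generic surface. Integrality is Lemma \ref{integral}.
Suppose that a rational curve $\Gamma\in|L|$ on this surface has a singular
point $P$ which is not a node. Let $W$ be the closure of the image of $P$ in
the universal surface over $\K_g$. Since $W$ is proper over $\K_g$, its fiber
$W_\nu$ is non-empty.

We claim that $W_\nu$ lies in the singular fibers of $\rho$. Any of its points
is a specialization of $P$ along a discrete valuation ring. The limit of
$\Gamma$ is a divisor as in \eqref{members}, and is the image of a stable map
of genus $0$, so it contains no smooth fiber. Away from the singular fibers
the limit is therefore the smooth curve $\sigma$, and a singular point of
$\Gamma$ cannot specialize there. This proves the claim.

We may regard $W_\nu$ as a closed subset of the generic Weierstrass surface
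over $k(\A)$, whose singular fibers lie over a single closed point of
$\P^1_{k(\A)}$. Hence, over any extension field, $W_\nu$ meets \emph{every}
singular fiber. Now the discriminant of the family $\cS_{t=0}$ is
$$-s\,(a_1^2+4a_2)^3a_6\pmod{s^2}.$$
By Hensel's lemma, this family has a singular fiber over a point of
$\P^1(\Lambda[[s]])$ reducing to $z_0$. Choose a point of this fiber, over the
prime $(t)$, which maps into $W$. By flatness it is a specialization of a point
$P'$ of $\cS_K$ with the same image as $P$ in the universal surface. Then $P'$
is again a singular point, other than a node, of a rational curve in $|L|$ on
$\cS_{\bar K}$. But its closure meets the fiber of $S_0$ over $z_0$,
contradicting Lemma \ref{connected}.
\end{proof}

For the count we use Beauville's theorem \cite{be}: if every member of $|L|$ on
a complex K3 surface is integral, then $N_g$ is the sum, over the rational
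curves in $|L|$, of the Euler characteristics of their compactified Jacobians,
and a nodal rational curve contributes $1$. The lifting argument below is
standard; compare \cite{bht}.

\begin{proof}[Proof of Theorem \ref{count}]
For $p=0$ this follows from Theorem \ref{nodal} and Beauville's theorem, so
suppose $p>0$. Take $(S,L)$ satisfying Theorem \ref{nodal}, and such that the
class of $L$ in $H^1(\Omega^1)$ is non-zero. The latter is an open condition,
and it holds at $\nu$. In the deformation space of $S$ over the Witt vectors
$W(k)$, the bundle $L$ then extends over a smooth hypersurface $\ell=0$.

Let $f:\P^1\to S$ be the normalization of a rational curve in $|L|$. It is an
immersion, so its normal bundle is $\O(-2)$, with $h^0=0$ and $h^1=1$. The
deformations of $(S,f)$ are therefore parametrized by a closed subscheme $e=0$
of the deformation space of $S$, defined by one equation. The image divisor of
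a deformation of $f$ extends $L$, so $e$ divides $\ell$. As $\ell$ is
irreducible and $e$ is not a unit, the two subschemes coincide. Thus $f$
extends uniquely to every deformation of $(S,L)$.

Choose a lift of $(S,L)$ over $W(k)$. On its geometric generic fiber, all
members of $|L|$ are integral. The normalization of a rational one specializes
to a stable map with integral image, which is therefore one of the maps $f$
above. So specialization is a bijection between the rational curves in $|L|$
on the two fibers. The lifted curves are nodal, because their specializations
are. By Beauville's theorem there are $N_g$ of them.
\end{proof}

\begin{rem}
The characteristic enters the local analysis only through the sizes of the
differences $c_i-c_j$. In characteristic $0$ they all vanish to first order in
$t$, whereas in characteristic $p$ they vanish to higher order when $p$ divides
$i-j$, so the poles of $\Phi_n$ fall into clusters. This is the reason for
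specializing past the smooth elliptic surfaces. Doing so supplies the factor
$s^n$ in \eqref{ratio}, which can be made small enough to separate the
solutions of $\Phi_n=1$ however tightly the poles are clustered.
\end{rem}

\end{document}
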